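\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,fullpage,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{vide}[prop]{}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{prop}

\newcommand{\D}{\mathcal{D}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\An}{\mathcal{A}}
\newcommand{\Ro}{\mathcal{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\RG}{\R\underline{\Gamma}}
\newcommand{\hdag}{{}^{\dag}}
\DeclareMathOperator{\Hom}{Hom}
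\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\sHom}{\R\mathcal{H}om}

\begin{document}
\title{Specialization of algebraic $\D$-modules\\ and the decomposition theorem without Frobenius structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P$ be a smooth projective scheme over a finitely generated domain of characteristic zero. On the $p$-adic fibres of $P$, consider the holonomic complexes generated by Dwork exponentials and by convergent regular connections with exponents in a group of non-Liouville numbers. We prove that, at almost all places, extension of scalars to Berthelot's ring $\D^\dag$ commutes with the six operations on these complexes, is fully faithful, and preserves lattices of submodules. The places to be excluded depend on the geometry and not on the connections. We deduce the decomposition, semisimplicity and relative hard Lefschetz theorems for the corresponding overholonomic modules, over any perfect field whose characteristic is large with respect to the degrees of the equations. No Frobenius structure is assumed and the rank is arbitrary.
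\end{abstract}

\tableofcontents

\section*{Introduction}

Let $\V$ be a complete discrete valuation ring with fraction field $K$ of characteristic $0$ and perfect residue field $k$ of characteristic $p$. Berthelot's arithmetic $\D$-modules \cite{Be02} are meant to play for $k$-varieties the role of holonomic $\D$-modules in characteristic zero and of constructible $\ell$-adic sheaves. Their six operations were obtained in three steps: Caro introduced overholonomicity \cite{Ca09}, he treated tensor products \cite{Ca06}, and with Tsuzuki he proved that overconvergent $F$-isocrystals are overholonomic \cite{CT}.

Two further properties are expected of such a theory. The first is a specialization theorem, saying that for large $p$ the operations in characteristic $p$ give the same results as in characteristic $0$. For \'etale sheaves this is \cite[\S6]{BBD}, and uniformity in $p$ for exponential sums is the subject of \cite{KL}. On the $p$-adic side, the comparisons known to us concern cohomology groups or particular complexes. Baldassarri and Chiarellotto \cite{BC} compared the de Rham and rigid cohomologies of a logarithmic connection, and \cite{CT} gives a local form of this. Li and Zhang \cite{LZ} compared the cohomologies of one exponential for almost all $p$. Xu and Zhu \cite{XZ}, and Xu and Yi \cite{XY}, compare algebraic and arithmetic $\D$-modules in order to construct Frobenius structures on certain rigid connections.

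The second property is the decomposition theorem for semisimple coefficients. In characteristic zero it was conjectured by Kashiwara \cite{Ka} and proved by Mochizuki \cite{Mo}. Abe and Caro \cite{AC} proved a $p$-adic decomposition theorem by means of weights, hence for pure Frobenius structures over a finite field. Many isocrystals have no Frobenius structure, for instance $t^\alpha$ with $\alpha\in\Z_p$ irrational.

We establish both properties in large characteristic, for the coefficients generated by tame isocrystals and Dwork exponentials. Fix a finitely generated domain $R$ of characteristic zero, a smooth projective $R$-scheme $P$, and finitely many triples $(U,f,g)$, where $U$ is smooth over $R$, $f$ is a function on $U$, and $g\colon U\to P$. Given $R\to\V$, consider the thick category generated by the complexes $g_+(E\,e^{\pi f})$ on $P_K$. Here $\pi^{p-1}=-p$, and $E$ is any convergent regular connection with exponents in a fixed group of non-Liouville numbers. Put $\Phi=\D^\dag\otimes_\D-$. After inverting one element of $R$, we obtain the following for all $R\to\V$.
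\begin{enumerate}
\item The functor $\Phi$ commutes with the six operations (\ref{th-comm}).
\item It is fully faithful. Its image is generated by the overholonomic complexes attached to the tame overconvergent isocrystals on the $U_k$, twisted by the Dwork isocrystals of the $f$ (\ref{th-ff}).
\item It induces bijections on submodules. In particular it sends simple modules to simple overholonomic modules (\ref{th-sub}).
\item The decomposition, semisimplicity and relative hard Lefschetz theorems hold for every semisimple module of its image (\ref{th-dec}).
\end{enumerate}
Corollary \ref{cor-dec} restates the last result in characteristic $p$ alone. We do not reach the full $p$-adic analogue of Kashiwara's conjecture: small characteristics are excluded, and so is wild ramification that is not generated by exponentials.

\bigskip
The paper is arranged as follows. The first chapter lists the results that we use, mainly from \cite{Ca06}, \cite{CT}, \cite{Sh} and \cite{Mo}. In the second chapter we study $\Phi$ over a fixed ring $\V$. The essential point is that it turns meromorphic singularities along a normal crossing divisor into overconvergent ones. In the regular case this is the theorem of Caro and Tsuzuki; we pass to exponential twists by an estimate on lattices. In the third chapter we spread out resolutions of singularities and prove the first two results. The last chapter concerns submodules. Full faithfulness does not control them, and direct images of exponentials are no longer given by explicit formulas. We restrict to a generic curve and apply the third chapter to Kummer twists of $W\otimes W^\vee$, where $W$ is the connection under study. This shows that the formal Turrittin decomposition of $W$ converges on whole residue discs, which forces every sub-isocrystal to be algebraic. Thus the commutation with tensor products is what yields simplicity.

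\bigskip
\noindent\textbf{Notation and conventions.}
The ring $\V$ is as above and contains a chosen root $\pi$ of $\pi^{p-1}=-p$. The letter $\Sigma$ denotes a subgroup of $\Z_p$ which contains $\Z_{(p)}$ and contains no $p$-adic Liouville number, for example $\Z_p\cap\overline{\Q}$. For a smooth $\V$-scheme $X$ we write $X_K$, $X_k$, $\widehat X$ for its two fibres and its completion, and $\D^\dag_X$ for $\D^\dag_{\widehat X,\Q}$. Supports of arithmetic $\D$-modules are understood in the special fibre.

A connection is a vector bundle with an integrable connection. We write $E\,e^{\pi f}$ for $(E,\nabla+\pi\,df)$. Duality is denoted by $\DD$, and $u^+=\DD u^!\DD$, $u_!=\DD u_+\DD$. For algebraic $\D$-modules the localization triangle is written $\RG_ZM\to M\to M(*Z)$. A thick subcategory is a strictly full triangulated subcategory stable under direct summands. A stratification is a finite ordered partition in which each part is open in the complement of the preceding ones.

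\section{Notation, definitions and known results}

\subsection{Arithmetic $\D$-modules}

\begin{vide}\label{facts}
Let $X$ be smooth and projective over $\V$. As in \cite[1.1.1]{Ca06}, we regard $D^{\mathrm b}_{\mathrm{coh}}(\D^\dag_X)$ as a full subcategory of Berthelot's category of quasi-coherent inductive systems. The functors $u_+$, $u^!$, $\boxtimes$, $\otimes$, $\RG^\dag_Z$ and $(\hdag Z)$ are computed there. We use the following facts; see \cite{Be96,Be02,Ca04,Ca09} and the summary in \cite[\S1]{Ca06}.
\begin{enumerate}
\item[(a)] There is a triangle $\RG^\dag_Z\to\mathrm{id}\to(\hdag Z)$. These functors commute with $u_+$ and $u^!$, and $\RG^\dag_Z\RG^\dag_{Z'}=\RG^\dag_{Z\cap Z'}$. A coherent complex $\G$ supported in $Z$ satisfies $(\hdag Z)\G=0$. Consequently $\Hom(\G,\E)=0$ whenever $\RG^\dag_Z\E=0$.
\item[(b)] For a closed immersion $i$ of smooth schemes, $i_+$ is an equivalence from coherent complexes to coherent complexes supported in the image, with inverse $i^!$.
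\item[(c)] Let $T$ be a divisor. A morphism of coherent $\D^\dag_X(\hdag T)$-modules which is bijective outside $T$ is bijective. A coherent $\D^\dag_X$-module is killed by $\RG^\dag_T$ if and only if it underlies a coherent $\D^\dag_X(\hdag T)$-module \cite[1.2.3]{Ca06}. Overconvergent isocrystals on the complement of $T$ are the coherent $\D^\dag_X(\hdag T)$-modules which are coherent over $\O_{\widehat X}(\hdag T)_\Q$.
\item[(d)] One has $\D^\dag_X\boxtimes\D^\dag_{X'}=\D^\dag_{X\times X'}$. Up to a shift, $\E\otimes\F=\Delta^!(\E\boxtimes\F)$, where $\Delta$ is the diagonal \cite[2.3.3, 2.3.9]{Ca06}.
\item[(e)] Overcoherent complexes form a thick subcategory stable under $u_+$, $u^!$, $(\hdag Z)$ and $\mathcal H^n$. Overholonomic complexes form a thick subcategory of it, stable under $u_+$.
\end{enumerate}
A nonzero overcoherent module will be called \emph{simple} if it has no nontrivial overcoherent submodule.
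\end{vide}

\subsection{Convergent connections and logarithmic isocrystals}

\begin{vide}\label{conv}
Let $U$ be a smooth $\V$-scheme. A connection $E$ on $U_K$ is \emph{convergent} if its completion $\widehat E$ on $\widehat U$ is a convergent isocrystal. In local coordinates this means
\[
\|\partial^{[n]}e\|\,\eta^{|n|}\longrightarrow0
\]
for every section $e$ and every $\eta<1$, where $\partial^{[n]}=\partial^n/n!$. The norm can be computed at the generic points of $U_k$, because $E$ is locally projective. Convergence is stable under inverse image, tensor product, dual, subquotient and extension \cite[\S6.2]{Ke}. For convergent $E$ one has $\D^\dag_U\otimes_\D E=\widehat E$ \cite[\S3.1]{Be90}.

We call $E$ \emph{admissible} if it is convergent and has regular singularities at infinity with exponents in $\Sigma$. This property is stable under the same constructions.
\end{vide}

\begin{defi}\label{good}
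A \emph{good triple} $(X,D,f)$ over a base consists of a smooth projective scheme $X$, a relative strict normal crossing divisor $D=\bigcup D_i$, and a morphism $f\colon X\to\PP^1$ with polar divisor $\Pi=\sum m_iD_i$, where the nonzero $m_i$ are invertible on the base. We write $j\colon U=X\setminus D\to X$ for the inclusion, and $i_I\colon D_I^\circ\to X$ for the stratum $\bigcap_{i\in I}D_i\setminus\bigcup_{i\notin I}D_i$. A stratum is \emph{polar} if it is contained in $\Pi$.
\end{defi}

In the rest of this chapter, $(X,D,f)$ is a good triple over $\V$.

\begin{lemm}\label{auto}
Let $E$ be a convergent connection on $U_K$. Then $E^\dag:=\O_{\widehat X}(\hdag D)_\Q\otimes j_+E$ is an overconvergent isocrystal. If $\bar E$ is a logarithmic extension of $E$ to a vector bundle on $X_K$, its completion is a convergent logarithmic isocrystal.
\end{lemm}

\begin{proof}
Work on an affine open with coordinates, where $D$ has an equation $h$. Embed a torsion-free coherent extension of $E$ in a free module. If $e$ is a section of this extension, so is $h^{c|n|}\partial^{[n]}e$, for a constant $c$. Its norm on $\widehat X$ equals its norm on $\widehat U$. Hence the norm of $\partial^{[n]}e$ on $\{|h|\ge\lambda\}$ is at most $\lambda^{-c|n|}\|\partial^{[n]}e\|$, which gives overconvergence. The same equality of norms, applied to the logarithmic operators $x^n\partial^{[n]}$ on $\bar E$, gives the second assertion.
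\end{proof}

\begin{vide}\label{known}
We need three theorems on logarithmic isocrystals.
\begin{enumerate}
\item[(a)] (Shiho \cite[\S3]{Sh}, extending a theorem of Kedlaya.) Fix representatives of $\Sigma/\Z$. Restriction is an equivalence from locally free convergent logarithmic isocrystals on $(X_k,D_k)$, with exponents among these representatives, to overconvergent isocrystals on $U_k$ with $\Sigma$-unipotent monodromy along $D_k$. We call the latter \emph{$\Sigma$-tame}.

By rigid GAGA, Deligne's logarithmic extension \cite[II.5]{De} and Lemma \ref{auto}, the $\Sigma$-tame isocrystals are therefore exactly the $E^\dag$ with $E$ admissible.
\item[(b)] (Caro--Tsuzuki \cite[\S2.2]{CT}.) Let $\E$ be a locally projective convergent logarithmic isocrystal on $(\widehat X,\widehat D)$. Assume that neither the exponents nor their differences are Liouville numbers, and that no exponent is a positive integer. Then
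$\D^\dag_X\otimes_{\D^\dag_{\log}}\E(D)\to\E(\hdag D)$ is an isomorphism.
\item[(c)] (Caro \cite{Ca18}.) An overconvergent isocrystal which acquires $\Sigma$-unipotent monodromy on an alteration is overholonomic.

This applies to $(E\,e^{\pi f})^\dag$ for $E$ admissible. Indeed the Dwork isocrystal $\mathcal L_{\pi f}=(e^{\pi f})^\dag$ becomes trivial on an Artin--Schreier covering.
\end{enumerate}
\end{vide}

\subsection{Algebraic $\D$-modules}

\begin{vide}\label{moch}
We use Mochizuki's theorem \cite[16.1.1, 19.4.1, 19.4.2]{Mo} in the following form. Let $u\colon P\to P'$ be a morphism of smooth projective varieties in characteristic zero, $\eta$ an ample class on $P$, and $M$ a semisimple holonomic module. Then $u_+M$ is a direct sum of shifted simple modules, and $\eta^n\colon\mathcal H^{-n}u_+M\to\mathcal H^nu_+M$ is bijective for $n\geq0$. Moreover the restriction of a semisimple connection to a smooth subvariety is semisimple. The theorem is stated over $\mathbb C$. It holds over any field of characteristic zero, since these properties are insensitive to extension of the base field.
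\end{vide}

\begin{lemm}\label{stalks}
Let $E$ be a regular connection on $U_K$ and $M=j_+(E\,e^{\pi f})$.
\begin{enumerate}
\item Let $y$ be a closed point of $D_{i,K}$. If $m_i\ne0$, or if $E$ has no integral exponent along $D_i$, then $i_y^+M=0$. In particular $i_I^+M=0$ for every polar stratum.
\item If $E$ is admissible and $D_I^\circ$ is not polar, the cohomology modules of $i_I^+M$ have the form $E'e^{\pi f}$ with $E'$ admissible.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose a logarithmic extension $\bar E$ with no nonzero integral exponent, and local coordinates with $D_i=\{x_i=0\}$. Put $\theta_i=x_i\partial_i$.

1. Up to a shift, $i_y^+M$ is the de Rham complex of $\widehat\O_y\otimes M$. This is a Koszul complex, and it suffices that one of the $\theta_i$ act bijectively. If $m_i\ne0$, then $\theta_i(f)$ is a unit times $f$, and $f^{-1}\nabla(\theta_i)$ is topologically nilpotent on each $\widehat\O_y\otimes\bar E(aD)$. So $\nabla(\theta_i)+\pi\theta_i(f)$ is bijective. In the remaining case we may assume $y\notin\Pi$. Then $\theta_i$ acts on each $x_i$-adic graded piece of $\widehat\O_y\otimes\bar E(aD)$ as the residue plus an integer, which is invertible.

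2. Since $f$ is regular near $D_I^\circ$, we may take $f=0$. By the usual local computation for regular connections \cite[II.3]{De}, $i_I^+j_+E$ is locally, up to a shift, the Koszul complex of the residues $\mathrm{Res}_i$, $i\in I$, on $\bar E|_{D_I^\circ}$. Here $\bar E|_{D_I}$ carries the logarithmic connection given by the other coordinates. That connection has exponents in $\Sigma$, and it is convergent by \ref{auto}. The same then holds for the cohomology of the Koszul complex. These conditions can be checked locally on $X$.
\end{proof}

\section{The specialization functor}

\subsection{Definition and first commutation properties}

\begin{vide}
Let $X$ be smooth and projective over $\V$. By direct image along $X_K\to X$, we identify coherent $\D_{X_K}$-modules with coherent modules over the sheaf $\D_X:=\D^{(0)}_{X/\V}\otimes\Q$. We also view $\D^\dag_X$ as a sheaf on $X$. It is flat over $\D_X$, being the union of the $\widehat\D^{(\ell)}_\Q$, where $\D^{(\ell)}$ is the noetherian ring of operators of level $\ell$. We get an exact functor
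\[
\Phi=\D^\dag_X\otimes_{\D_X}-\ \colon\ D^{\mathrm b}_{\mathrm{coh}}(\D_{X_K})\longrightarrow D^{\mathrm b}_{\mathrm{coh}}(\D^\dag_X),
\]
and $\Phi(\O)=\O_{\widehat X,\Q}$ by \ref{conv}.
\end{vide}

\begin{prop}\label{formal}
On all coherent complexes, $\Phi$ commutes with $\DD$, with $\boxtimes$, and with $u_+$ for morphisms $u\colon X\to X'$ of smooth projective $\V$-schemes.
\end{prop}

\begin{proof}
In each case there is a natural comparison morphism. For $\DD$ and $\boxtimes$ the question is local, and the morphism is bijective on free modules (see \ref{facts}(d)).

For $u_+$, use right modules. Every coherent module is a quotient of a finite sum of modules $L\otimes_\O\D_X$, with $L$ a line bundle on $X$. Both functors have finite cohomological amplitude, so it suffices to treat these modules. For them both sides equal $\R u_*L\otimes^{\mathbb L}_\O\D^\dag_{X'}$. On the algebraic side this is the projection formula. On the arithmetic side one applies the projection formula at each level and modulo each power of $p$, and passes to the limits, using that $\R u_*L$ is perfect.
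\end{proof}

\subsection{The case of a normal crossing divisor}

\begin{prop}\label{key}
Let $(X,D,f)$ be a good triple over $\V$, let $E$ be admissible on $U_K$, and put $M=j_+(E\,e^{\pi f})$. Then the canonical morphism $\Phi M\to(E\,e^{\pi f})^\dag$ is an isomorphism. In particular $\Phi M$ is overholonomic and $\RG^\dag_D\Phi M=0$.
\end{prop}

\begin{proof}
The last sentence follows from the first by \ref{known}(c) and \ref{facts}(c). Let $\bar E$ be a logarithmic extension of $E$, twisted by a large multiple of $D$. We may assume that no exponent is a positive integer and that $\bar E\,e^{\pi f}$ generates $M$.

\emph{Step 1: the case $f=0$.} We have $j_+E=\D_X\otimes_{\D_{\log}}\bar E(D)$. Let $\E$ be the completion of $\bar E$, which is a convergent logarithmic isocrystal by \ref{auto}. A $\D_{\log}$-linear map from $\bar E(D)$ to a coherent $\widehat\D^{(\ell)}_\Q$-module extends to a continuous map on $\E(D)$, which is $\widehat\D^{(\ell)}_{\log}$-linear by density. Hence $\Phi(j_+E)=\D^\dag_X\otimes_{\D^\dag_{\log}}\E(D)$. This is $E^\dag$ by \ref{known}(b).

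\emph{Step 2: the map $\Phi M\to\D^\dag_X(\hdag\Pi)\otimes_{\D_X}M$ is bijective.} We work on a small affine open $\Spec A$ of $X$ around a point of $D_{1,k}$, with $m_1\ne0$. There $1/f\in A$ is an equation of $\Pi$. Put $\varepsilon=e^{\pi f}$. Let $L_0$ be a finitely generated $A$-lattice in the module of sections of $\bar E$, and set $L=L_0\varepsilon$.

Let $B_\ell=A[pf^{p^{\ell+1}}]$ be Berthelot's ring \cite[\S4.2]{Be96}. It is stable under $\D^{(\ell)}$, and $B_\ell\D^{(\ell)}=\D^{(\ell)}B_\ell$ is a noetherian ring. The two modules to be compared are obtained from the lattices $\D^{(\ell)}L$ and $\D^{(\ell)}B_\ell L$ of $M$ by completing $p$-adically, inverting $p$ and passing to the limit over $\ell$. So it is enough to find, for each $\ell$, an integer $c$ with
\begin{equation}\label{cofinal}
B_\ell L\subset p^{-c}\,\D^{(\ell+2)}L .
\end{equation}
This can be checked on a finite \'etale covering. Extracting an $m_1$-th root of a unit, we may assume that $f=\prod x_i^{-m_i}$.

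Put $\vartheta=-x_1\partial_1/m_1$. Then $\vartheta f=f$, so that $\binom{\vartheta}{n}\varepsilon=\frac{(\pi f)^n}{n!}\varepsilon$. The Leibniz rule and Vandermonde's identity give, for $e\in L_0$,
\begin{equation}\label{vander}
f^n\,e\,\varepsilon=\frac{n!}{\pi^n}\sum_{a+b=n}\binom{\vartheta}{a}\Bigl(\Bigl(\binom{-\vartheta}{b}e\Bigr)\varepsilon\Bigr).
\end{equation}
As $p\nmid m_1$, the operator $\binom{\pm\vartheta}{a}$ is a $\Z_{(p)}$-linear combination of the $\binom{x_1\partial_1}{i}=x_1^i\partial_1^{[i]}$ with $i\le a$. Normalize the valuation by $v(p)=1$. The denominators in \eqref{vander} are bounded as follows.
\begin{itemize}
\item One has $v(n!/\pi^n)\ge-1-\log_pn$.
\item By \ref{auto}, $\binom{-\vartheta}{b}e$ has a denominator of valuation $o(b)$ with respect to $L_0$.
\item The operator $\lfloor a/p^{\ell+2}\rfloor!\,\binom{\vartheta}{a}$ lies in $\D^{(\ell+2)}$, and this factorial has valuation at most $n/p^{\ell+2}$.
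\end{itemize}
Take $n=qp^{\ell+1}$. Then $f^ne\varepsilon$ has a denominator of valuation at most $q/p+o(q)$ with respect to $\D^{(\ell+2)}L$. The $A$-module $B_\ell L$ is spanned by the $p^qf^{qp^{\ell+1}}e\varepsilon$, with $e$ in a finite set. This proves \eqref{cofinal}.

\emph{Step 3: untwisting.} Conjugation by $\varepsilon$ is an automorphism $\tau$ of $\D_X[f]$, given by
\[
\tau(\partial^{[n]})=\sum_{i\le n}\gamma_i\,\partial^{[n-i]},\qquad \gamma_i=\varepsilon^{-1}\partial^{[i]}\varepsilon .
\]
Since $\pi^q/q!\in\V$ for all $q$, we have $\gamma_i\in f^{2|i|}A$. The sections of $\D^\dag_X(\hdag\Pi)$ are the series $\sum a_{q,n}f^q\partial^{[n]}$ with $\|a_{q,n}\|\le C\eta^{q+|n|}$ for some $C$ and some $\eta<1$. So $\tau$ and $\tau^{-1}$ extend to this ring. Outside $\Pi$ the same holds, the $\gamma_i$ being integral.

Now $M$ is the twist of $j_+E$ by $\tau$. Hence $\D^\dag_X(\hdag\Pi)\otimes M$ is the twist by $\tau$ of $\D^\dag_X(\hdag\Pi)\otimes j_+E$. By Step 1 the latter is $(\hdag\Pi)E^\dag=E^\dag$, whose twist is $(E\,e^{\pi f})^\dag$. We conclude by Step 2.
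\end{proof}

\subsection{Solutions on a residue polydisc}

\begin{lemm}\label{sol}
Let $X$ be smooth projective over $\V$ of relative dimension $d$. Let $x\in X(\V)$, and let $\An$ be the ring of analytic functions on the open residue polydisc of $x$. Let $M$ be a coherent $\D_{X_K}$-module such that $i_x^!\Phi M$ has finite-dimensional cohomology. Then $\mathrm{Ext}^n_\D(M,\An)$ is dual to $\mathcal H^{d-n}i_x^!\Phi M$ for all $n$.
\end{lemm}

\begin{proof}
Take an affine neighbourhood of $x$ with coordinates $t$ vanishing at $x$, and a resolution $F^\bullet$ of $M$ by free modules of finite rank. Then $i_x^!\Phi M[d]=Q\otimes_\D F^\bullet$, where $Q=\D^\dag/(t)\D^\dag$. This is the space of series $\sum a_n\partial^{[n]}$ whose coefficients $a_n\in K$ decrease geometrically. It is an inductive limit of Banach spaces with compact transition maps. The pairing $(\partial^{[n]},h)\mapsto(\partial^{[n]}h)(0)$ identifies its continuous dual with $\An$. Hence $\Hom_\D(F^\bullet,\An)$ is the continuous dual of $Q\otimes_\D F^\bullet$. By the open mapping theorem, a complex of such spaces with finite-dimensional cohomology has strict differentials with closed images. The Hahn--Banach theorem gives the result.
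\end{proof}

\section{Commutation with the six operations at almost all places}

In the rest of the paper, $R$ is a finitely generated domain of characteristic zero, and $P$, $P'$ are smooth projective $R$-schemes. To \emph{shrink} $R$ is to invert a nonzero element. We may assume $R$ smooth over $\Z$.

\subsection{Places and charts}

\begin{defi}
A \emph{place} $s$ of $R$ consists of $(\V,\pi,\Sigma)$ as in the conventions, for any prime $p$, together with a ring homomorphism $R\to\V$. A property holds \emph{for almost all $s$} if it holds for all places after shrinking $R$.
\end{defi}

\begin{vide}\label{generic}
Let $R\subset R'$ be a smooth extension of finitely generated domains, and $s$ a place of $R$. The local ring of $\Spec(R'\otimes_R\V)$ at a generic point of the special fibre is a discrete valuation ring. Embedding it in a complete one $\V'$ with perfect residue field gives a place of $R'$, which we call \emph{generic over $s$}.

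Suppose that a property holds for almost all places of $R'$. Then, for almost all $s$, there are generic places over $s$ and the property holds for all of them. Indeed, after shrinking $R$, the fibres of $\Spec R'$ are nonempty and a given proper closed subset is nowhere dense in each of them.
\end{vide}

\begin{defi}
A \emph{chart} of $P$ is a triple $c=(U,f,g)$, where $U$ is a smooth quasi-projective $R$-scheme, $f\in\Gamma(U,\O)$, and $g\colon U\to P$ is any morphism. For a place $s$ and an admissible connection $E$ on $U_K$, put
\[
M(c,E)=g_+(E\,e^{\pi f})\in D^{\mathrm b}_{\mathrm{hol}}(\D_{P_K}).
\]
For a finite set $\cc$ of charts, $D_\cc(s)$ is the thick subcategory generated by all the $M(c,E)$ with $c\in\cc$.
\end{defi}

\begin{vide}\label{geom}
After shrinking $R$ we can perform two constructions, neither of which involves $E$.
\begin{enumerate}
\item[(a)] Any stratification of $U$ can be refined into one by smooth $R$-schemes $U_i$. Let $c_i$ be the restricted charts. By the localization triangles, $M(c,E)$ is an iterated extension of shifts of the $M(c_i,E|_{U_i})$. Thus, given a closed subscheme $Z\subset P$, we may enlarge $D_\cc(s)$ so that every chart satisfies $g(U)\subset Z$ or $g(U)\cap Z=\emptyset$.
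\item[(b)] By Hironaka's theorem over the fraction field of $R$, there is a good triple $(X,D,f)$ with $U=X\setminus D$ such that $g$ extends to $\bar g\colon X\to P$. By \ref{formal} and \ref{key},
\begin{equation}\label{gen}
\Phi M(c,E)=\bar g_+(E^\dag\otimes\mathcal L_{\pi f}).
\end{equation}
\end{enumerate}
\end{vide}

\subsection{Stability properties in characteristic zero}

\begin{lemm}\label{snc}
Let $(X,D,f)$ be a good triple over $\V$. Let $\mathcal C_f$ be the category of holonomic complexes $N$ on $X_K$ such that $i_I^!N=0$ for the polar strata, and such that for the other strata the cohomology modules of $i_I^!N$ have the form $E\,e^{\pi f}$ with $E$ admissible. Then $\mathcal C_f$ is the thick subcategory generated by the $i_{I+}(E\,e^{\pi f})$ for non-polar strata. One has $\DD\mathcal C_f=\mathcal C_{-f}$. The simple constituents of the cohomology of an object of $\mathcal C_f$ belong to $\mathcal C_f$.
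\end{lemm}

\begin{proof}
The first assertion follows from the localization triangles. The second follows from \ref{stalks}, applied to the closures of the strata.

For the third, we use induction on the number of strata in a closed union of strata supporting $N$. Let $i=i_I$ be an open stratum of this union; it is an affine immersion. The cone of $N\to i_+i^!N$ falls under the induction hypothesis. So we may assume that $N=i_+W$, with $W=E\,e^{\pi f}$ and $E$ simple and admissible. The cone of $i_!W\to i_+W$ lies in $\mathcal C_f$ and also falls under the induction hypothesis. Therefore the cokernel of this map and all its constituents lie in $\mathcal C_f$. Hence so does the image, which is the remaining constituent of $i_+W$.
\end{proof}

\begin{prop}\label{stab}
Fix $u\colon P\to P'$ and a closed subscheme $Z\subset P$.
\begin{enumerate}
\item Consider one of the functors $u_+$, $u^!$, $\boxtimes$, $\otimes$, $\DD$, $\RG_Z$, $(*Z)$, and finite sets of charts for its arguments. There is a finite set $\cc'$ of charts such that, for almost all $s$, the functor maps the corresponding categories into $D_{\cc'}(s)$.
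\item For every $\cc$ there is a finite set $\cc^+\supset\cc$ such that, for almost all $s$, every subquotient of a cohomology module of an object of $D_\cc(s)$ belongs to $D_{\cc^+}(s)$.
\end{enumerate}
\end{prop}

\begin{proof}
1. It suffices to treat generators. For $u_+$ compose $g$ with $u$, and for $\boxtimes$ take products of charts. For $\RG_Z$ and $(*Z)$ use \ref{geom}(a). This also covers $i^!$ for a closed immersion $i$. A general $u^!$ is obtained, up to a shift, from $\O\boxtimes-$ and from the immersion of the graph. The tensor product is obtained from $\boxtimes$ and $\Delta^!$. For $\DD$, choose $(X,D,f)$ as in \ref{geom}(b). Then $\DD M(c,E)$ lies in $\bar g_+\mathcal C_{-f}$, so the charts $(D_I^\circ,-f,\bar g)$ attached to the non-polar strata suffice.

2. Add to $\cc$ the charts $(D_I^\circ,f,\bar g)$. A simple constituent of the cohomology of an object of $D_\cc(s)$ occurs in some $M(c,E)$. So it occurs in $\bar g_+N$ for a simple constituent $N$ of $j_+(E\,e^{\pi f})$. By \ref{snc}, $\bar g_+N\in D_{\cc^+}(s)$. By \ref{moch}, our constituent is a shifted direct summand of $\bar g_+N$. A general subquotient is an iterated extension of such constituents.
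\end{proof}

\begin{prop}\label{constr}
Given $\cc$, after shrinking $R$ there is a stratification of $P$ by smooth connected affine $R$-schemes $S$ such that $i_S^!M$ has $\O$-coherent cohomology for all $s$ and all $M\in D_\cc(s)$.
\end{prop}

\begin{proof}
We use noetherian induction, applying \ref{geom} over the ring of functions of a stratum. We thus choose the strata $S$ so that each $g^{-1}(S)$ is stratified by open parts of good triples $(X,D,f)$ over $S$. By base change, it suffices to show that the direct image on $S_K$ of $M=j_+(E\,e^{\pi f})$ is $\O$-coherent when $E$ is regular.

The module $M$ is generated by $L=\bar E\,e^{\pi f}$ for a suitable logarithmic extension $\bar E$. Locally on $X_K$, a vector field on $S_K$ has a lift $\xi$ tangent to $D$ such that $\xi(f)$ is regular. Indeed, near $\Pi$ one corrects any lift tangent to $D$ by a multiple of a vertical logarithmic field $\vartheta$ with $\vartheta f=f$. Such lifts preserve $L$. Therefore $M=\D_{X/S}L$ is coherent over $\D_{X/S}$. Resolving it by induced modules shows that its relative de Rham cohomology is coherent.
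\end{proof}

\subsection{Commutation and full faithfulness}

\begin{theo}\label{th-comm}
Fix $u\colon P\to P'$, a closed subscheme $Z\subset P$, and finite sets $\cc$, $\cc'$ of charts of $P$, $P'$. For almost all $s$, the functor $\Phi$ sends $D_\cc(s)$ to overholonomic complexes. For $M,N\in D_\cc(s)$ and $M'\in D_{\cc'}(s)$ there are functorial isomorphisms
\begin{gather*}
\Phi u_+M\simeq u_+\Phi M,\qquad \Phi u^!M'\simeq u^!\Phi M',\qquad \Phi\DD M\simeq\DD\Phi M,\\
\Phi(M\otimes N)\simeq\Phi M\otimes\Phi N,\qquad
\Phi\RG_ZM\simeq\RG^\dag_Z\Phi M,\qquad \Phi(M(*Z))\simeq(\hdag Z)\Phi M .
\end{gather*}
\end{theo}

The six operations for morphisms of quasi-projective $R$-schemes, smooth or not, are composites of these functors. By \ref{stab}, the theorem applies to any fixed finite sequence of them.

\begin{proof}
Overholonomicity follows from \eqref{gen}, \ref{key} and \ref{facts}(e). The functors $u_+$, $\DD$ and $\boxtimes$ were treated in \ref{formal}.

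Adapt the charts to $Z$ as in \ref{geom}(a). If $g(U)\cap Z=\emptyset$, then $\bar g^{-1}(Z)\subset D$. By \eqref{gen}, \ref{key} and \ref{facts}(a), this gives $\RG^\dag_Z\Phi M(c,E)=0$. The complex $M(*Z)$ lies in the thick subcategory generated by these $M(c,E)$, so $\RG^\dag_Z\Phi(M(*Z))=0$. On the other hand $\Phi\RG_ZM$ is coherent and supported in $Z$. Hence both arrows in
\[
\Phi\RG_ZM\longleftarrow\RG^\dag_Z\Phi\RG_ZM\longrightarrow\RG^\dag_Z\Phi M
\]
are isomorphisms, and likewise for $(\hdag Z)$.

If $i$ is a closed immersion of smooth schemes with image $Z$, we deduce from \ref{facts}(a),(b) that
\[
i^!\Phi M\simeq i^!\RG^\dag_Z\Phi M\simeq i^!\Phi i_+i^!M\simeq i^!i_+\Phi i^!M\simeq\Phi i^!M .
\]
Apply this to $\O\boxtimes M'$ and the graph of $u$, and to $M\boxtimes N$ and the diagonal. This gives the remaining two isomorphisms.
\end{proof}

\begin{defi}
Choose compactifications as in \ref{geom}(b). We denote by $D^\dag_\cc(s)$ the thick subcategory of $D^{\mathrm b}_{\mathrm{coh}}(\D^\dag_{P_\V})$ generated by the $\bar g_+(\E\otimes\mathcal L_{\pi f})$, where $(U,f,g)\in\cc$ and $\E$ runs through all $\Sigma$-tame overconvergent isocrystals on $U_k$.
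\end{defi}

\begin{theo}\label{th-ff}
For almost all $s$, the functor $\Phi\colon D_\cc(s)\to D^\dag_\cc(s)$ is an equivalence.
\end{theo}

\begin{proof}
By \eqref{gen} and \ref{known}(a), the generators correspond. Idempotents split in $D_\cc(s)$. So it suffices to show that the map
\[
\kappa(M,N)\colon\R\Hom_\D(M,N)\longrightarrow\R\Hom_\D(M,\Phi N)=\R\Hom_{\D^\dag}(\Phi M,\Phi N)
\]
is a quasi-isomorphism. For $M=\O$ and any coherent $N$, this is \ref{formal} for the structural morphism.

Let $\Delta$ be the diagonal of $P$, and let $A$ belong to the category attached to a fixed finite set of charts of $P\times P$. The source and the target of $\kappa(\Delta_+\O,A(*\Delta))$ vanish, by \ref{th-comm} and \ref{facts}(a). The map $\kappa(\Delta_+\O,\Delta_+\Delta^!A)$ is identified with $\kappa(\O,\Delta^!A)$, because $\Delta_+$ is fully faithful in both theories. Hence $\kappa(\Delta_+\O,A)$ is a quasi-isomorphism. By duality, so is $\kappa(A,\Delta_+\O)$.

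Take $A=M\boxtimes\DD N$. A $\D_{P\times P}$-module $B$ supported on the diagonal is a sheaf on $P$ with two commuting actions of $\D_P$. Functorially in $B$, one has
\[
\R\Hom_{\D_{P\times P}}(M\boxtimes\DD N,B)=\R\Hom_{\D_P}\bigl(M,\sHom_{\D_P}(\DD N,B)\bigr).
\]
The morphism $\Delta_+\O\to\Phi\Delta_+\O=\Delta_+\O_{\widehat P,\Q}$ is the natural map $\D_P\otimes\omega^{-1}\to\D^\dag_P\otimes\omega^{-1}$, where $\omega$ is the canonical bundle. By biduality, $\sHom_{\D_P}(\DD N,-)$ transforms it into a shift of $N\to\Phi N$. Thus $\kappa(A,\Delta_+\O)$ is a shift of $\kappa(M,N)$.
\end{proof}

\section{Preservation of simplicity and the decomposition theorem}

\subsection{The case of curves}

In this section $\bar C$ is a smooth projective curve over $R$, and $j\colon C\to\bar C$ is the complement of finitely many disjoint sections. We fix a finite set $\cc$ of charts of $\bar C$. For each boundary section $x$ we choose, after shrinking $R$, a rational function $z$ which generates the ideal of $x$ in a neighbourhood of $x$.

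Given a place, let $\An$ be the ring of analytic functions on the disc $|z|<1$, and $\Ro$ the Robba ring in $z$. The ring $\An[1/z]$ is contained both in $K((z))$ and in $\Ro$.

\begin{lemm}\label{local}
For almost all $s$, the following holds for every connection $G$ on $C_K$ with $j_+G\in D_\cc(s)$.
\begin{enumerate}
\item For $\alpha\in\Z_{(p)}$, the connection $G\otimes z^\alpha$ has the same horizontal sections over $\An[1/z]$, over $K((z))$ and over $\Ro$.
\item For $\alpha\in\Q\setminus\Z_{(p)}$, it has no nonzero horizontal section over $K((z))$.
\end{enumerate}
\end{lemm}

\begin{proof}
1. The connection $z^{\alpha}$ is admissible on the open subset of $C$ where $z$ is a unit. Let $M$ be the direct image of $(G\otimes z^\alpha)^\vee$ from this open subset to $\bar C_K$, and let $\delta=i_{x+}K$. By \ref{stab}, both lie in $D_{\cc'}(s)$ for a set $\cc'$ independent of $G$ and $\alpha$. The spaces to be compared are the $\Hom_\D(M,B)$, where $B$ is one of the three rings.

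We have $i_x^!M=0$, so $\R\Hom_\D(M,K[[z]])=0$. By \ref{th-comm} we also have $i_x^!\Phi M=0$, so $\R\Hom_\D(M,\An)=0$ by \ref{sol}. Now
\[
K((z))/K[[z]]=\An[1/z]/\An=\delta,\qquad \Ro/\An=\D^\dag/\D^\dag z=\Phi\delta ,
\]
the second identification coming from $\partial^{[n]}z^{-1}=(-1)^nz^{-n-1}$. So the first two spaces equal $\Hom_\D(M,\delta)$, and the third equals $\Hom_\D(M,\Phi\delta)$. These agree by \ref{th-ff}.

2. The de Rham complex of $G\otimes z^\alpha$ over $K((z))$ is a shift of $i_x^+(j_+G\otimes z^\alpha)$. We show that $i_x^+(M(*x)\otimes z^\alpha)=0$ for every $M\in D_\cc(s)$. By \ref{geom} we may assume that $M=M(c,E)$ with $g(U)\cap x=\emptyset$. We may also assume that $\bar g^*x=\sum n_iD_i$, the nonzero $n_i$ being invertible in $R$. If $n_i\ne0$, the exponents of $E\otimes g^*z^\alpha$ along $D_i$ lie in $n_i\alpha+\Z_p$, so they are not integers. The assertion follows from \ref{stalks}.1 and proper base change.
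\end{proof}

\begin{prop}\label{curve}
For almost all $s$, the following holds. If $W$ is a convergent connection on $C_K$ with $j_+W\in D_\cc(s)$, then every sub-isocrystal $F$ of $W^\dag$ comes from a subconnection of $W$.
\end{prop}

\begin{proof}
We claim that at each boundary point, $F\otimes\Ro$ is generated by elements of $W\otimes\An[1/z]$. Granting this, extend $W$ to a vector bundle on $\bar C_K$. After multiplication by a power of $z$, the generators become sections of this bundle on the residue disc. The saturation of the subsheaf they generate is a subbundle which agrees with $F$ on an outer annulus. These subbundles glue with $F$ to an analytic subbundle on the whole curve. It is algebraic by GAGA, and it is stable under the connection because $F$ is.

To prove the claim we may replace $K$ by a finite extension and $z$ by a root $w=z^{1/e}$. Indeed, one recovers generators over $\Ro$ by taking components in a basis of the extension. By \ref{stab}, Lemma \ref{local} applies to $G=W\otimes W^\vee$.

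By Turrittin's theorem \cite[Ch.~7]{Ke}, a simple constituent of rank $e'$ of $W\otimes\overline K((z))$ is induced from a module of rank one over $\overline K((z^{1/e'}))$. Then $G\otimes z^{1/e'}$ has a nonzero formal horizontal section. By \ref{local}.2, $e'$ is prime to $p$. So we can choose $e$ prime to $p$, and enlarge $K$, in such a way that
\[
W\otimes K((w))=\bigoplus_iL_i\otimes J_i ,
\]
with $L_i$ of rank one and $J_i$ unipotent and indecomposable, of rank $r_i$.

Apply \ref{local}.1 with $\alpha=a/e$ for $0\le a<e$. It shows that the algebra $A$ of horizontal endomorphisms of $W$ is the same over $K((w))$, over $\An[1/z][w]$, and over the Robba ring $\Ro'=\Ro[w]$. By the formal decomposition, $A$ contains orthogonal idempotents $\epsilon_i$ with sum $1$ and traces $r_i$. It also contains nilpotent elements $\nu_i\in\epsilon_iA\epsilon_i$ with $\nu_i^{r_i-1}\epsilon_i\ne0$.

Differential modules over $\Ro'$ form an abelian category. The module $\epsilon_i(W\otimes\Ro')$ has rank $r_i$, and the powers of $\nu_i$ filter it by mutually isomorphic modules of rank one. After grouping terms we obtain
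\[
W\otimes\Ro'=\bigoplus_hL'_h\otimes J'_h ,
\]
with the $L'_h$ of rank one and pairwise non-isomorphic, and the $J'_h$ unipotent.

Distinct summands have no common constituent, so every submodule is a direct sum of submodules of the summands. Unipotent modules over $\Ro'$ are equivalent to finite-dimensional vector spaces with a nilpotent operator. Every invariant subspace of such a space is a sum of images of endomorphisms, because a largest Jordan block surjects onto each cyclic subspace. Hence $F\otimes\Ro'$ is a sum of images of elements of $A$. These elements are defined over $\An[1/z][w]$, which proves the claim.
\end{proof}

\subsection{The general case}

\begin{prop}\label{strata}
Let $S$ be a smooth connected affine $R$-scheme. Let $j\colon S\to\bar S$ be a smooth projective compactification whose boundary $D$ is a relative strict normal crossing divisor, and let $\cc$ be a finite set of charts of $\bar S$. For almost all $s$, every connection $W$ on $S_K$ with $j_+W\in D_\cc(s)$ has the following properties.
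\begin{enumerate}
\item It is convergent, and $\Phi(j_+W)=W^\dag$.
\item If $W$ is irreducible, so is the overconvergent isocrystal $W^\dag$.
\end{enumerate}
\end{prop}

\begin{proof}
1. Let $R'=\Gamma(S,\O)$, and let $x$ be the tautological $R'$-point of $S$. Apply \ref{th-comm} over $R'$ at the places which are generic over $s$ (see \ref{generic}). It shows that $i_x^!\Phi(j_+W_{K'})$ is a shift of the fibre of $W$ at $x$. By \ref{sol}, the solutions of $W$ on the residue polydisc of $x$ form a space of dimension equal to the rank. So all formal solutions at $x$ converge there. This says that $|(\partial^{[n]}e)(x)|\,\eta^{|n|}\to0$ for every section $e$ and every $\eta<1$. The absolute value at $x$ is the one attached to a generic point of $S_k$, and every generic point occurs. Hence $W$ is convergent.

By \ref{auto} there is a morphism $\Phi(j_+W)\to W^\dag$, and by \ref{conv} it is bijective outside $D$. Both modules are coherent over $\D^\dag(\hdag D)$, the first one by \ref{th-comm}. It is therefore bijective, by \ref{facts}(c).

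2. Let $d$ be the relative dimension of $S$. We may assume $d\ge1$. Embed $S$ in an affine space and cut it by $d-1$ affine hyperplanes with indeterminate coefficients. There is a domain $R'$, \'etale over the polynomial ring in these coefficients, over which the resulting curve $C$ is as in the previous section and maps with its compactification to $\bar S$. Take a place of $R'$ generic over $s$, with field $K'$. By \ref{stab} and \ref{generic}, we may apply \ref{curve} to $W|_C$ over $K'$.

The coefficients of the hyperplanes are algebraically independent over $K$. So the successive hyperplanes are non-characteristic for the direct images of $W\otimes W^\vee$, and of its restrictions, to projective space. The weak Lefschetz theorem for holonomic modules, which follows from Artin vanishing, gives
\[
\End(W|_C)=\End(W)\otimes_KK' .
\]
Moreover $W|_C$ is semisimple by \ref{moch}.

Let $F\ne0$ be a sub-isocrystal of $W^\dag$. Let $I\subset\End(W)$ be the subspace of endomorphisms which map $W^\dag$ into $F$; its formation commutes with extension of $K$. By \ref{curve}, $F|_C$ comes from a subconnection of $W|_C$. This subconnection is the image of a nonzero idempotent $a\in\End(W)\otimes K'$. The morphism $W^\dag\to W^\dag/F$ induced by $a$ vanishes on $C$, which meets every component of $S$ over $\V'$. So it vanishes everywhere, and $I\ne0$. Since $\End(W)$ is a division algebra, $F=W^\dag$.
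\end{proof}

\begin{theo}\label{th-sub}
Let $\cc$ be a finite set of charts of $P$. For almost all $s$, and for every module $N\in D_\cc(s)$, the functor $\Phi$ gives a bijection from the submodules of $N$ onto the overcoherent submodules of $\Phi N$. All of these are overholonomic. In particular $N$ is simple, or semisimple, if and only if $\Phi N$ is.
\end{theo}

\begin{proof}
By \ref{stab}.2, all subquotients of $N$ lie in $D_{\cc^+}(s)$. We apply the preceding results to $\cc^+$. In particular $\Phi$ is exact and fully faithful on these subquotients, and their images are overholonomic.

\emph{Simple modules.} Let $N\in D_{\cc^+}(s)$ be simple. Let $i\colon S\to P$ be the stratum of \ref{constr} which contains the generic point of its support, and let $Z$ be the complement of $S$ in its closure. Then $N$ is the image of $i_!W\to i_+W$ for an irreducible connection $W$ on $S_K$. We have $N(*Z)=i_+W$ and $(\DD N)(*Z)=i_+W^\vee$.

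By \ref{th-comm} and \ref{facts}(a), there is no nonzero morphism from a coherent complex supported in $Z$ to $\Phi i_+W$ or to $\Phi i_+W^\vee$. Now $\Phi N$ is a submodule of $\Phi i_+W$ and a quotient of $\DD\Phi i_+W^\vee$. So it has no nonzero coherent submodule or quotient supported in $Z$.

For each of the finitely many strata, choose $j\colon S\to\bar S$ as in \ref{strata} such that $i$ extends to $g\colon\bar S\to P$. Then $g^{-1}(Z)=D$ as sets, and $g^!(N(*Z))=j_+W$. By \ref{stab}, Proposition \ref{strata} applies to $W$, and by \ref{th-comm} we get $g^!(\hdag Z)\Phi N=W^\dag$.

Let $\F\subset\Phi N$ be overcoherent. Then $g^!(\hdag Z)\F$ is coherent over $\D^\dag(\hdag D)$. The image of its $\mathcal H^0$ in $W^\dag$ is a coherent $\D^\dag(\hdag D)$-submodule. It is a sub-isocrystal, since $\O(\hdag D)_\Q$ has noetherian rings of sections on affine opens. By \ref{strata} it is $0$ or $W^\dag$. Outside $Z$ the morphism $g$ is a closed immersion. So by \ref{facts}(b), either $\F$ or $\Phi N/\F$ is supported in $Z$, and therefore vanishes. Thus $\Phi N$ is simple.

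\emph{Arbitrary modules.} The map on submodules is injective, because $\Phi$ is exact and faithful. We prove surjectivity, for all subquotients of the given module, by induction on the length. Let $\F\ne0$ be an overcoherent submodule of $\Phi N$, and let $(N_r)$ be a composition series of $N$. Take the least $r$ with $\F\cap\Phi N_r\ne0$. This intersection is overcoherent, so it maps isomorphically onto the simple module $\Phi(N_r/N_{r-1})$. By full faithfulness, its inclusion in $\Phi N$ comes from a simple submodule $L\subset N$. Now apply the induction hypothesis to $\F/\Phi L\subset\Phi(N/L)$.
\end{proof}

\subsection{Decomposition, semisimplicity and hard Lefschetz without Frobenius structure}

An ample line bundle on $P$ has a Chern class $\eta$ in $H^2_{\mathrm{dR}}(P_K)=H^2_{\mathrm{rig}}(P_k/K)$. In both theories this group is $\Hom(\O,\O[2])$, and $\eta$ acts on any complex by $\mathrm{id}\otimes\eta$.

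\begin{theo}\label{th-dec}
Fix $u\colon P\to P'$, an ample class $\eta$ on $P$, and a finite set $\cc$ of charts of $P$. For almost all $s$, every semisimple module $\M\in D^\dag_\cc(s)$ has the following properties.
\begin{enumerate}
\item The complex $u_+\M$ is a direct sum of shifted simple overholonomic modules.
\item For all $n\ge0$, the morphism $\eta^n\colon\mathcal H^{-n}u_+\M\to\mathcal H^nu_+\M$ is an isomorphism.
\end{enumerate}
\end{theo}

\begin{proof}
By \ref{th-ff}, $\M=\Phi M$ with $M\in D_\cc(s)$. The cohomology modules of $M$ lie in $D_{\cc^+}(s)$, where $\Phi$ is exact and faithful. So $M$ is a module, and it is semisimple by \ref{th-sub}. By \ref{moch} we have $u_+M\simeq\bigoplus N_i[n_i]$ with $N_i$ simple. The $N_i$ belong to the category attached to the charts $(U,f,u\circ g)$. Hence $u_+\M\simeq\bigoplus\Phi N_i[n_i]$, and the $\Phi N_i$ are simple and overholonomic by \ref{th-sub}.

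Add the chart $(P,0,\mathrm{id})$ to $\cc$. The isomorphism $\Phi(M\otimes N)\simeq\Phi M\otimes\Phi N$ is functorial in $N$. Applied to $\eta\colon\O\to\O[2]$, it identifies the image under $\Phi$ of the action of $\eta$ on $M$ with the action of $\eta$ on $\M$. The second assertion now follows from \ref{moch} and the exactness of $\Phi$.
\end{proof}

To state the result in characteristic $p$, call an overconvergent isocrystal on a smooth $k$-variety $Y$ \emph{$\Sigma$-tame} if it has $\Sigma$-unipotent monodromy along the boundary of every smooth projective compactification of $Y$ with strict normal crossing boundary.

\begin{coro}\label{cor-dec}
For all integers $n,\delta\geq 1$ there is an integer $p_0(n,\delta)$ with the following property. Let $(\V,\pi,\Sigma)$ be as in the conventions, with $p>p_0$. Let $Z\subset\PP^n_k\times\PP^n_k$ be defined by forms of degree at most $\delta$ in each set of variables, and let $h,h'$ be forms of bidegree $(\delta,\delta)$. Assume that $Y=Z\setminus\{h=0\}$ is smooth, and put $f=h'/h$. Let $\E$ be an irreducible $\Sigma$-tame overconvergent isocrystal on $Y$, of any rank.

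Then the direct image of $\E\otimes\mathcal L_{\pi f}$ in $\PP^n\times\PP^n$ has a unique simple submodule $\M$, its intermediate extension. The complex $\mathrm{pr}_{2+}\M$ is a direct sum of shifted simple overholonomic modules, and it satisfies the relative hard Lefschetz theorem for $\O(1,1)$.
\end{coro}

\begin{proof}
The data $(Z,h,h')$ are parametrized by a scheme $B$ of finite type over $\Z$. Let $\Spec R$ be an integral locally closed subscheme of $B$ of characteristic zero. After shrinking, $R$ is smooth over $\Z$, and the universal $Y$ either is smooth over $R$ or has no smooth fibre. In the first case we shrink further, so that \ref{geom}(b), \ref{th-sub} and \ref{th-dec} hold at all places for $\cc^+$. Here $\cc$ consists of the chart $c=(Y,f,\text{inclusion})$.

By noetherian induction, finitely many such subschemes cover $B_\Q$. Their union is constructible, so it contains $B\otimes\mathbb F_p$ for all $p$ larger than some $p_0$. For such $p$, our data define a homomorphism $R\to k$ for one of these rings. It lifts to $R\to\V$ by smoothness, which gives a place.

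By \ref{known}(a), $\E=E^\dag$ with $E$ admissible, and $E$ is irreducible because $\E$ is. By \eqref{gen}, the direct image of $\E\otimes\mathcal L_{\pi f}$ is $\Phi M(c,E)$. Since $Y$ is affine, $M(c,E)$ is a module, and it has a unique simple submodule. We conclude by \ref{th-sub} and \ref{th-dec}.
\end{proof}

\begin{thebibliography}{BBD}

\bibitem[AC]{AC} T.~Abe, D.~Caro, \emph{Theory of weights in $p$-adic cohomology}, Amer. J. Math. 140 (2018).

\bibitem[BC]{BC} F.~Baldassarri, B.~Chiarellotto, \emph{Algebraic versus rigid cohomology with logarithmic coefficients}, in: Barsotti Symposium in Algebraic Geometry, Academic Press, 1994.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Be90]{Be90} P.~Berthelot, \emph{Cohomologie rigide et th\'eorie des $\D$-modules}, in: $p$-adic Analysis (Trento, 1989), Lecture Notes in Math. 1454, 1990.

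\bibitem[Be96]{Be96} P.~Berthelot, \emph{$\D$-modules arithm\'etiques I. Op\'erateurs diff\'erentiels de niveau fini}, Ann. Sci. \'Ecole Norm. Sup. 29 (1996).

\bibitem[Be02]{Be02} P.~Berthelot, \emph{Introduction \`a la th\'eorie arithm\'etique des $\D$-modules}, Ast\'erisque 279 (2002).

\bibitem[Ca04]{Ca04} D.~Caro, \emph{$\D$-modules arithm\'etiques surcoh\'erents. Application aux fonctions $L$}, Ann. Inst. Fourier 54 (2004).

\bibitem[Ca06]{Ca06} D.~Caro, \emph{Stabilit\'e par produit tensoriel de la surholonomie}, arXiv preprint, first version May 2006.

\bibitem[Ca09]{Ca09} D.~Caro, \emph{$\D$-modules arithm\'etiques surholonomes}, Ann. Sci. \'Ecole Norm. Sup. 42 (2009).

\bibitem[Ca18]{Ca18} D.~Caro, \emph{Unipotent monodromy and arithmetic $\D$-modules}, arXiv:1404.5856.

\bibitem[CT]{CT} D.~Caro, N.~Tsuzuki, \emph{Overholonomicity of overconvergent $F$-isocrystals over smooth varieties}, Ann. of Math. 176 (2012); arXiv:0803.2105.

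\bibitem[De]{De} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, 1970.

\bibitem[Ka]{Ka} M.~Kashiwara, \emph{Semisimple holonomic $\D$-modules}, in: Topological Field Theory, Primitive Forms and Related Topics, Progr. Math. 160, 1998.

\bibitem[KL]{KL} N.~Katz, G.~Laumon, \emph{Transformation de Fourier et majoration de sommes exponentielles}, Publ. Math. IH\'ES 62 (1985).

\bibitem[Ke]{Ke} K.~Kedlaya, \emph{$p$-adic Differential Equations}, Cambridge University Press, 2010.

\bibitem[LZ]{LZ} S.~Li, D.~Zhang, \emph{Exponentially twisted de Rham cohomology and rigid cohomology}, arXiv:2111.05689.

\bibitem[Mo]{Mo} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque 340 (2011).

\bibitem[Sh]{Sh} A.~Shiho, \emph{On logarithmic extension of overconvergent isocrystals}, Math. Ann. 348 (2010); arXiv:0806.4394.

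\bibitem[XY]{XY} D.~Xu, L.~Yi, \emph{Frobenius structure on rigid connections and arithmetic applications}, arXiv:2603.09252.

\bibitem[XZ]{XZ} D.~Xu, X.~Zhu, \emph{Bessel $F$-isocrystals for reductive groups}, Invent. Math. 227 (2022).

\end{thebibliography}
\end{document}
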